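\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\BF}{BF}
\DeclareMathOperator{\SW}{SW}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pps}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Removing Seiberg-Witten monopoles by a change of metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

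\begin{abstract}
Let $M$ be a closed oriented 4-manifold with $b_+\ge b_1+2$, and consider a $Spin^c$-structure with non-torsion fundamental class. We prove that the unperturbed Seiberg-Witten equations have a solution for every riemannian metric if and only if the Bauer-Furuta invariant is non-zero. In expected dimension zero the same holds with the Seiberg-Witten invariant, for $b_+\ge2$ and any $b_1$. The proof shows that changes of the metric alone can imitate large, nonlocal and nonlinear perturbations of the equations.
\end{abstract}

\section*{Introduction}
Let $M$ be a closed connected oriented smooth 4-manifold. Given a metric $g$ and a $Spin^c$-structure $\xi$, with spinor bundle $W=W_+\oplus W_-$ and determinant line bundle $L$, the Seiberg-Witten equations \cite{Witten} for a unitary connection $A$ on $L$ and a positive spinor $\psi$ are
\begin{equation}\tag{$SW_\xi$}
D_A\psi=0,\qquad \rho(F_A^+)=[\psi^*\otimes\psi]_0 .
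\end{equation}
Their solutions are called monopoles. We write $c(\xi)=c_1(L)$ for the fundamental class and $d(\xi)$ for the expected dimension of the moduli space. Once $\xi$ is chosen, the metric is the only parameter. This article asks when a change of metric can make all the monopoles disappear.

Scala \cite{Scala} asked whether variations of the metric can replace the usual perturbation by a self-dual form. He studied this for transversality, and obtained a positive answer near K\"ahler metrics. The geometric applications raise a global form of the same question. The adjunction inequality and the curvature estimates of LeBrun \cite{LeBrun} need only one monopole, but for a metric that one is free to choose. Following Kronheimer \cite{Kronheimer}, $c(\xi)$ is called a \emph{monopole class} when ($SW_\xi$) has a solution for every metric. This is the case if the invariant $\SW(M,\xi)$ is non-zero, or if its stable cohomotopy refinement $\BF(M,\xi)$, due to Bauer and Furuta \cite{BF,Bauer}, is non-zero; see \cite{IL,Kotschick} for applications. To our knowledge no converse was available, even for simply connected manifolds. The closest result is linear: the index is the only obstruction to a metric without harmonic spinors on a connected spin manifold (Maier \cite{Maier} in dimension at most four, Ammann, Dahl and Humbert \cite{ADH} in general).

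The vanishing of the invariant says that the monopoles can be removed by an abstract compact perturbation. Such a perturbation is large, nonlocal and nonlinear, whereas the metric enters ($SW_\xi$) only through local coefficients. We pass from one to the other in four steps. First, by adding rapidly oscillating terms to the spinor, we replace the abstract perturbation by a linear term $K_A\psi$ in the Dirac equation. Second, we approximate $K_A$ by a superposition of parallel transports along paths. Third, we attach about $\eps^{-3}$ handles of radius $\eps$ to $M$, at the ends of such paths; as $\eps\to0$ their combined effect on the Dirac equation is the required operator. Finally we cancel each handle by a surgery, which gives back $M$. The scalar curvature has no uniform lower bound in the third step, so the usual a priori estimate degenerates. Replacing it is the main analytic point.

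Several ingredients have earlier sources. Holonomy perturbations are familiar from instanton theory \cite{Floer}. Nonlocal limits of scalar diffusion operators, obtained from many small handles or thin connections, appear in \cite{BK,CS}. The last step uses metrics of Gromov-Lawson type \cite{GL}, and the principle that surgery on a loop imposes a holonomy condition on monopoles; see \cite{Sung,Qiu} for its effect on the invariants. We prove all the analytic statements in the form needed here. Our result is the following.

\medskip
\noindent{\bf Theorem.} {\it Suppose that $b_+(M)\ge2$, and let $\xi$ be a $Spin^c$-structure such that $c(\xi)$ is not torsion.
\begin{itemize}
\item[(a)] If $b_+\ge b_1+2$, for instance if $M$ is simply connected, then ($SW_\xi$) has a solution for every metric if and only if $\BF(M,\xi)\neq0$.
\item[(b)] If $d(\xi)\le0$, with no condition on $b_1$, then ($SW_\xi$) has a solution for every metric if and only if $d(\xi)=0$ and $\SW(M,\xi)\ne0$.
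\end{itemize}
Moreover, for each integer $d_0$ there is a non-empty $C^1$-open set of metrics which have no monopole for any of the structures $\xi$ with $d(\xi)\ge d_0$ that fall under (a) or (b) and have zero invariant.}
\medskip

Torsion classes must be excluded, since they carry reducible solutions for every metric. Consequences, and a comment on the products $S^1\times N$, are given in subsection \ref{conseq}.

\section{Monopoles and abstract perturbations}
This section contains a compactness lemma, used at several stages, and the topological part of the proof. General facts on the equations are as in \cite{Morgan}.

\subsection{Conventions}
Clifford multiplication satisfies $v\cdot v=-|v|^2$. Let $\sigma(\psi)$ be the imaginary self-dual form with $\rho(\sigma(\psi))=[\psi^*\otimes\psi]_0$, so that the second equation reads $F_A^+=\sigma(\psi)$. When the metric varies we keep the hermitian bundle $W$ fixed, as in \cite[\S1]{Scala}; the coefficients of $D_A$ then depend smoothly on the 1-jet of the metric. We write $\|\cdot\|_p$ for the $L^p$ norm. The Weitzenb\"ock formula is
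\begin{equation}\label{weitz}
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14 s_g+\tfrac12\rho(F_A^+),
\end{equation}
where $s_g$ is the scalar curvature. By the maximum principle, a monopole satisfies
\begin{equation}\label{maxp}
|\psi|^2\le\max(0,-\min s_g).
\end{equation}
A pair $(A,\tilde\psi)$ is a monopole for $w^2g$ if and only if $\psi=w^{3/2}\tilde\psi$ satisfies, for $g$,
\begin{equation}\label{conf}
D_A\psi=0,\qquad F_A^+=w^{-1}\sigma(\psi).
\end{equation}
Over an open set with a spin structure, of spinor bundle $S$, we have $W=S\otimes E$ with $E^2=L$, and $A$ induces a connection on $E$. Conjugation exchanges the monopoles of $\xi$ and those of the conjugate structure $\bar\xi$.

Throughout, $\mc S$ denotes a set of $Spin^c$-structures on which $c(\xi)^2$, or equivalently $d(\xi)$, is bounded below.

\subsection{A compactness lemma}
We say that smooth metrics $g_j$ converge \emph{tamely} to a smooth metric $g$ if they are bounded in $C^1$, converge uniformly, and their first derivatives converge in measure. In this situation, for $2\le p<\infty$ and $j$ large, every connection for a structure in $\mc S$ satisfies
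\begin{equation}\label{CZ}
\|F_A\|_p\le C_p(1+\|F_A^+\|_p).
\end{equation}
Indeed, Hodge theory and the $L^p$ elliptic estimate give $\|F_A\|_p\le C(\|F_A^+\|_p+\|F_A\|_2)$ for $g$, and $\|F_A\|_2^2=2\|F_A^+\|_2^2-4\pi^2c(\xi)^2$. Replacing $g$ by $g_j$ changes $F_A^+$ by $o(1)|F_A|$, which can be absorbed.

\begin{lemma}\label{compact}
Let $g_j\to g$ tamely, let $\xi_j\in\mc S$, and let $(A_j,\phi_j)$ be configurations of class $L^5_1$ for $(g_j,\xi_j)$ such that
\[
\|D_{A_j}\phi_j\|_{10}\le C_0\|\phi_j\|_{10},\qquad
\|F_{A_j}^+-\sigma(\phi_j)\|_5=o(1)\,(1+\|\phi_j\|_{10}^2).
\]
Then $\|\phi_j\|_{10}+\|F_{A_j}\|_5\le C_1$ for large $j$, where $C_1$ depends only on $C_0$, $\mc S$ and the metrics. Along a subsequence, $\xi_j$ is constant and, after gauge transformations, $(A_j,\phi_j)$ converges uniformly and weakly in $L^5_1$. The limit $(A,\phi)$ satisfies $F_A^+=\sigma(\phi)$, and $D_{A_j}\phi_j$ converges weakly to $D_A\phi$.
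\end{lemma}
\begin{proof}
We drop the index. Apply \eqref{weitz} to $\phi$, pair with $|\phi|^6\phi$ and integrate by parts:
\[
\int|\phi|^6|\nabla\phi|^2+\tfrac14\int|\phi|^{10}\le
C\int|D_A\phi|\,|\phi|^6|\nabla\phi|-\tfrac14\int s_{g_j}|\phi|^8+C\int|F_A^+-\sigma(\phi)|\,|\phi|^8 .
\]
In coordinates, $s_{g_j}\,d\mathrm{vol}$ is a sum of bounded terms and first derivatives of bounded terms. The scalar curvature term is therefore at most $C\int(|\phi|^8+|\phi|^7|\nabla\phi|)$. Absorbing the gradients and using H\"older's inequality gives
$\|\phi\|_{10}^{10}\le C\|\phi\|_{10}^8+o(1)\|\phi\|_{10}^{10}$.
This bounds $\|\phi\|_{10}$, and \eqref{CZ} bounds $\|F_A\|_5$. In particular only finitely many structures occur.

In Coulomb gauge, with harmonic part in a fundamental domain, the connections are bounded in $L^5_1$. So are the spinors, by the elliptic estimate for the Dirac operator. It remains to use the compactness of $L^5_1\subset C^0$.
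\end{proof}

In particular, for a given metric only finitely many $\xi\in\mc S$ have a monopole, and the absence of monopoles for all $\xi\in\mc S$ is a $C^1$-open condition.

\subsection{Removable structures}
Fix $g$, $\xi$, and a connection $A_0$ with harmonic curvature. In Coulomb gauge $A=A_0+h+a$, with $h$ harmonic and $a$ coexact. The remaining gauge group is $S^1\times\Lambda$, where $\Lambda\simeq H^1(M,\Z)$ consists of the harmonic maps $M\to S^1$ equal to $1$ at a base point. Divide by $\Lambda$, and complete the source in $L^2_5$ and the target in $L^2_4$. The equations become an $S^1$-equivariant map of Hilbert bundles over the torus $\Pic$ parametrized by $h$:
\[
\F=l+\mathsf c:\mc C\to\mc D,\qquad l(a,\psi)=(D_{A_0+h}\psi,\ d^+a),\qquad
\mathsf c(a,\psi)=(\tfrac12a\cdot\psi,\ F_{A_0}^+-\sigma(\psi)).
\]

We use the following facts from \cite[\S\S2--3]{BF}. The map $l$ is Fredholm, $\mathsf c$ is compact, and $\F$ is proper, with bounded preimages of bounded sets. Trivialize $\mc D=\Pic\times H$. For a large finite-dimensional invariant subspace $V\subset H$, with projection $\pi_V$, the space $U=l^{-1}(V)$ is a vector bundle, and $f=l+\pi_V\mathsf c:U\to V$ has no zero on a large sphere bundle of $U$. Enlarging $V$ changes this boundary map, up to equivariant homotopy, by a fibrewise join with the identity. Its fibrewise suspension represents $\BF(M,\xi)$. If there is no monopole, then $\BF(M,\xi)=0$.

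\begin{definition}
An \emph{abstract perturbation} is a continuous equivariant fibre-preserving map $k:\mc C\to\mc D$ with relatively compact image, which vanishes outside a bounded set and on $\{\psi=0\}$. The structure $\xi$ is \emph{removable at $g$} if $\F+k$ has no zero for some such $k$.
\end{definition}

As in \cite{Scala}, we call $g$ \emph{$c$-good} if $F_{A_0}^+\neq0$. Removability implies this condition, so it implies that $c(\xi)$ is not torsion.

\begin{pps}\label{topology}
Let $b_+\ge2$ and let $g$ be $c(\xi)$-good. Then $\xi$ is removable at $g$ in each of the following cases:
\begin{itemize}
\item[(a)] $b_+\ge b_1+2$ and $\BF(M,\xi)=0$;
\item[(b)] $d(\xi)<0$, or $d(\xi)=0$ and $\SW(M,\xi)=0$.
\end{itemize}
\end{pps}
\begin{proof}
Choose $R$ so that all zeros of $\F$ satisfy $\|x\|<R$. By properness and the compactness of $\mathsf c$, we may take $V$ so large that $\F+t(\pi_V-1)\mathsf c$ has no zero for $R\le\|x\|\le3R$ and $0\le t\le1$. We also require $V$ to contain the harmonic self-dual forms. Let $D\subset U$ be the disc bundle of radius $R$, and $D^0$ its $S^1$-fixed locus. Then $f$ has no zero on $\partial D\cup D^0$. We claim that it extends from this set to an equivariant map $\tilde f:D\to V\setminus\{0\}$.

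In case (a), the suspension of $f|_{\partial D}$ is equivariantly null-homotopic for some $V$. This suspension is the boundary map for $V\oplus\R$. After enlarging $V$, the map $f|_{\partial D}$ is therefore itself null-homotopic, and extends over $D$ without zeros. Let $V^0$ be the fixed part of $V$. Since
\[
\dim D^0=b_1+\dim V^0-b_+\le\dim V^0-2,
\]
the restrictions to $D^0$ of this extension and of $f$ are homotopic in $V^0\setminus\{0\}$ relative to the boundary. Equivariant homotopy extension gives $\tilde f$.

In case (b), remove from $D$ a small tubular neighbourhood of $D^0$ and divide by $S^1$. We obtain a compact connected oriented manifold of dimension $\dim V+d(\xi)$, on which $f$ is a section of an oriented bundle of rank $\dim V$, non-zero on the boundary. If $d(\xi)<0$ there is no obstruction to a nowhere vanishing extension. If $d(\xi)=0$ the only obstruction is the relative Euler number. This is the signed count of zeros, namely $\pm\SW(M,\xi)$. The claim follows.

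Put $\tilde f=f$ on $U\setminus D$ and let $\pi_U$ be the projection onto $U$. Choose cut-offs $\beta_n$, for $n=1,2$, equal to $1$ on $[0,nR]$ and to $0$ beyond $(n+1)R$. Set
\[
k(x)=\beta_1(\|x\|)\,(\tilde f-f)(\pi_Ux)+\beta_2(\|x\|)\,(\pi_V-1)\mathsf c(x).
\]
This is an abstract perturbation. There is no zero of $\F+k$ with $\|x\|\ge2R$, by the choice of $V$. A zero with $\|x\|\le2R$ has $l(x)\in V$, hence lies in $U$ and is a zero of $\tilde f$. So there is none.
\end{proof}

Sections \ref{seclinear} to \ref{secsurgery} prove the following statement, which holds with no assumption on the Betti numbers.

\begin{theorem}\label{main}
Suppose that every $\xi\in\mc S$ is removable at a metric $g$. Then there is a metric on $M$ for which ($SW_\xi$) has no solution for any $\xi\in\mc S$.
\end{theorem}

\section{Linear perturbations of the Dirac operator}\label{seclinear}
Here we replace an abstract perturbation by one that leaves the curvature equation unchanged and is linear in the spinor. The metric $g$ and the structure $\xi$ are fixed.

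\subsection{A normal form}
Let $\mc A$ be the space of connections $A_0+h+a$ of class $L^5_1$, with the topology of \emph{uniform} convergence. A \emph{family} is a continuous $\Lambda$-equivariant map $h\mapsto e(h)$ with values in smooth spinors. Fix a finite partition of unity $\sum\varrho_\iota^2=1$ on $\Pic$, subordinate to evenly covered open sets, and a lift of each of these sets. A smooth spinor $e$ then defines families $\varrho_\iota e$, extended from the lifts by equivariance.

\begin{lemma}\label{normal}
If $\xi$ is removable, there are positive families $u_1,\dots,u_m$, finitely many negative families $\chi_i$ and imaginary self-dual forms $\eta_i$, and bounded continuous $\Lambda$-invariant functions $k_i:\mc A\times\C^m\to\C$ and $k'_i:\mc A\times\C^m\to\R$, with the following properties.
\begin{itemize}
\item[(i)] For $|z|=1$ we have $k_i(A,zv)=zk_i(A,v)$ and $k'_i(A,zv)=k'_i(A,v)$.
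\item[(ii)] For some $R$, these functions vanish unless $\|a\|_\infty<R$ and $1/R<|v|<R$.
\item[(iii)] With $v=v_A(\phi):=\big(\int\langle\phi,u_\alpha(h)\rangle\big)_{\alpha=1}^m$, the following equations have no solution:
\begin{equation}\label{normaleq}
D_A\phi+\sum k_i(A,v)\chi_i=0,\qquad F_A^+=\sigma(\phi)+\sum k'_i(A,v)\eta_i .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
Let $\F+k$ have no zero. On forms, let $Q_n$ be the projection onto the first $n$ eigenforms of the Laplacian. On spinors, let $Q_n\phi=\sum u\int\langle\phi,u\rangle$, where $u$ runs over the families obtained from the first $n$ orthonormal eigenspinors of $\nabla_{A_0}^*\nabla_{A_0}$. These operators are uniformly bounded and converge strongly to the identity. Put $k^n=Q_nkQ_n$.

For large $n$, $\F+k^n$ has no zero. Otherwise, since the images of the $k^n$ lie in one compact set and $\F$ is proper, such zeros would accumulate at a zero of $\F+k$. Fix such an $n$. Then $k^n$ has the form required in (i) and (iii), and vanishes for $v=0$.

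The zeros of $\F+tk^n$, for $0\le t\le1$, form a compact set. So no zero appears if we cut off $k^n$ where $\|a\|_\infty$ or $|v|$ is very large. The part of this compact set where $v=0$ consists of zeros of $\F+k^n$, hence is empty. So we may also cut off $k^n$ near $v=0$. Finally, $L^5_1$ solutions of \eqref{normaleq} are smooth, by elliptic regularity.
\end{proof}

\begin{lemma}\label{squares}
For every smooth imaginary self-dual form $\eta$ there is a finite list $\mc E(\eta)$ of positive families such that $\eta=\sum_{e\in\mc E(\eta)}\sigma(e(h))$ for all $h$.
\end{lemma}
\begin{proof}
On a closed ball, $\eta$ is a sum of two nowhere vanishing forms. Each is of the form $\sigma(e)$, because $\sigma$ is a circle fibration away from zero. Patch by a partition of unity by squares on $M$, and then pass to the families $\varrho_\iota e$.
\end{proof}

\subsection{Reading the spinor in the curvature}
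A \emph{kernel} is a bounded continuous map $(A,x,y)\mapsto K_A(x,y)\in\Hom(W_{+,y},W_{-,x})$, defined for $A\in\mc A$ and equivariant under $\Lambda$. We also write $K_A$ for the associated integral operator.

\begin{pps}\label{linear}
If $\xi$ is removable, there is a kernel such that the equations
\begin{equation}\label{lineareq}
(D_A+K_A)\psi=0,\qquad F_A^+=\sigma(\psi)
\end{equation}
have no solution of class $L^5_1$ with $A\in\mc A$.
\end{pps}

We shall make $\psi$ the sum of a spinor $\phi$ and oscillating terms. The average of the oscillations produces the perturbation of the curvature equation. Their interference records the matrix $vv^*$ in $F_A^+$, where $K_A$ can read it.

\begin{proof}
Let $P$ denote a complex $m\times m$ matrix. By Tietze's theorem there are bounded continuous $\Lambda$-invariant functions $\kappa_{i\alpha}(A,P)\in\C$ and $\theta_i(A,P)\in\R$, vanishing if $\|a\|_\infty\ge R$ or $|P|\ge R^2$, such that
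\[
\kappa_{i\alpha}(A,vv^*)=k_i(A,v)\,\bar v_\alpha/|v|^2,\qquad \theta_i(A,vv^*)=k'_i(A,v)/|v|^2 .
\]
Let $t(A)$ be a continuous function of $\|a\|_\infty$, equal to $1$ up to $R$ and to $0$ beyond $R+1$. Fix an imaginary self-dual form $\eta_0$ with $\|\eta_0\|_2=1$, and a Morse function $f$ on $M$.

We form a finite list of terms $\nu=1,2,\dots$, each with an index $\alpha(\nu)\le m$, a family $e_\nu$ and an amplitude $t_\nu(A,P)$:
\begin{itemize}
\item[(I)] for each $i$, each sign, each $e\in\mc E(\pm\eta_i)$ and each $\alpha$, one term of amplitude $\sqrt{\max(0,\pm\theta_i)}$;
\item[(II)] for each sign, each $e\in\mc E(\pm\eta_0)$ and each $\alpha$, two terms of amplitude $t(A)$.
\end{itemize}
The two signs in (II) cancel in the following sum, so that
\begin{equation}\label{mean}
\sum_\nu t_\nu^2\,|v_{\alpha(\nu)}|^2\sigma(e_\nu)=|v|^2\sum_i\theta_i\eta_i .
\end{equation}
Put $n_0=0$ and $n_\nu=3^\nu$. The differences $n_\nu-n_{\nu'}$, for $\nu\ne\nu'$, are non-zero and pairwise distinct. For $\lambda>0$ define
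\[
P_\lambda(A)_{\alpha\beta}=\sum_{e\in\mc E(\eta_0)}\int_M \exp\big(-i\lambda(n_\nu-n_{\nu'})f\big)\,\langle F_A^+,\eta_0\rangle .
\]
Here $\nu$ is the first term of type (II) attached to $(+,e,\alpha)$, and $\nu'$ is the second one attached to $(+,e,\beta)$. Integration by parts shows that $P_\lambda$ is continuous on $\mc A$. Evaluating all coefficients at $(A,P_\lambda(A))$, and with $v=v_A(\psi)$, set
\[
\zeta=\sum_\nu t_\nu \exp(i\lambda n_\nu f)\,v_{\alpha(\nu)}\,e_\nu,\qquad
K_A\psi=\sum_{i,\alpha}\kappa_{i\alpha}v_\alpha\chi_i-D_A\zeta .
\]
For each $\lambda$ this defines a kernel, which vanishes for $\|a\|_\infty\ge R+1$. We show that it works for large $\lambda$.

Suppose that $(A_j,\psi_j)$ solves \eqref{lineareq} for $\lambda_j\to\infty$. Then $\|a_j\|_\infty\le R+1$, since otherwise we would have a solution of \eqref{normaleq}. We may assume $h_j\to h$. The spinor $\phi_j=\psi_j-\zeta_j$ satisfies
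\begin{equation}\label{phieq}
D_{A_j}\phi_j+\sum\kappa_{i\alpha}v_{j,\alpha}\chi_i=0 .
\end{equation}
We use the Riemann-Lebesgue lemma: $\int\exp(i\lambda f)u\to0$ as $|\lambda|\to\infty$, uniformly for $u$ in a compact subset of $C^0$. It gives $v_j=v_{A_j}(\phi_j)+o(1)|v_j|$. Hence \eqref{phieq} and the elliptic estimate give $|v_j|+\|\phi_j\|_{L^5_1}\le C\|\phi_j\|_2$.

Along a subsequence, either $\|\phi_j\|_2$ is bounded and we put $N_j=1$, or $N_j:=\|\phi_j\|_2\to\infty$. We may assume that $\phi_j/N_j\to\phi$ uniformly, that $v_j/N_j\to v$, and that $t(A_j)$ and the coefficients $\theta_i$ converge to limits $t^\infty$ and $\theta_i^\infty$. Expand $F_{A_j}^+=\sigma(\phi_j+\zeta_j)$ according to the frequencies $n_\nu-n_{\nu'}$. By \eqref{mean} and the distinctness of the frequencies,
\begin{equation}\label{twolimits}
N_j^{-2}F_{A_j}^+\rightharpoonup\sigma(\phi)+|v|^2\sum\theta_i^\infty\eta_i,\qquad
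N_j^{-2}P_{\lambda_j}(A_j)\to(t^\infty)^2vv^* .
\end{equation}

Suppose $N_j\to\infty$. The first limit is zero, because $a_j$ is bounded. Since $\phi\ne0$, this forces $v\ne0$ and $\theta^\infty\ne0$. Then $\|a_j\|_\infty<R$ for large $j$, so $t^\infty=1$ and $|P_{\lambda_j}(A_j)|\to\infty$. But this gives $\theta^\infty=0$, a contradiction.

Thus $N_j=1$. The forms $F_{A_j}^+$ are uniformly bounded, so a subsequence of $A_j$ converges in $\mc A$ to some $A$, and $v=v_A(\phi)$. If $\|a\|_\infty\le R$, then $P_{\lambda_j}(A_j)\to vv^*$. If $\|a\|_\infty>R$, all of $\kappa,\theta,k,k'$ vanish near $A$. In both cases \eqref{phieq} and \eqref{twolimits} show that $(A,\phi)$ solves \eqref{normaleq}, which is impossible.
\end{proof}

\section{Holonomy perturbations}
We now express the kernels by data that refer neither to $A$ nor to $\xi$. From here on, $g$ and $\mc S$ are as in Theorem \ref{main}. No $\xi\in\mc S$ is isomorphic to $\bar\xi$, since $c(\xi)$ is not torsion. Because conjugation preserves monopoles, we may keep one member of each conjugate pair. So we assume $\mc S\cap\bar{\mc S}=\emptyset$.

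\subsection{Bridges and networks}
\begin{definition}
A \emph{bridge} $b=(\gamma,\Gamma)$ consists of a Lipschitz path $\gamma:[0,1]\to M$, from a point $q$ to a point $p$, and a product $\Gamma$ of an odd number of unit vectors in the Clifford algebra of $T_pM$. Its transport is the odd unitary map
\[
T_A(b)=\Gamma\circ\Par_A(\gamma):W_q\to W_p ,
\]
where $\Par_A$ is the parallel transport of spinors.
\end{definition}
Bridges with Lipschitz constant at most $\ell$ form a compact metric space $\mc B_\ell$ under uniform convergence. On it, $T_A(b)$ is jointly continuous in $b$, in $A$ for the $C^0$ topology, and in the metric for the $C^1$ topology.

\begin{definition}
A \emph{network} is a finite positive Borel measure $\mathfrak m$ on some $\mc B_\ell$ whose images under the two endpoint maps are bounded by a multiple of the volume measure. For every $Spin^c$-structure it defines operators $H_A$, from positive to negative spinors, by
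\begin{equation}\label{Hdef}
\int_M\langle H_A\phi,\chi\rangle=\int\big(\langle T_A(b)\phi(q),\chi(p)\rangle+\langle T_A(b)^*\phi(p),\chi(q)\rangle\big)\,d\mathfrak m(b).
\end{equation}
\end{definition}

Fix a point $x$. Let $\lambda$ be a piecewise smooth loop at $x$, and let $s\in Spin(T_xM)$ lift its Levi-Civita holonomy. Then $\Par_A(\lambda)=z_{\lambda,s}(A)\,s$ with $z_{\lambda,s}(A)\in S^1$. These functions of $A$ are gauge invariant and are closed under products and conjugation. Let $\mc R_x$ be their \emph{real} linear span.

\begin{lemma}\label{SWei}
Let $\mc K$ be a compact subset of the disjoint union of the spaces $\mc A/\Lambda$, for $\xi\in\mc S$. Every continuous $f:\mc K\to\C$ is a uniform limit of elements of $\mc R_x$ that are bounded by $\sup|f|+1$ on all connections of all $Spin^c$-structures.
\end{lemma}
\begin{proof}
Each connection defines a character $z(A)$ of the monoid of pairs $(\lambda,s)$. The quotient $z(A')/z(A)$ is the holonomy of the line bundle by which the two structures differ. So $z(A)$ determines the structure and the gauge class of $A$. Conjugating $A$ conjugates $z(A)$.

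If $\mathrm{Re}\,z(A)=\mathrm{Re}\,z(A')$, linear independence of characters gives $z(A')=z(A)$ or $z(A')=\overline{z(A)}$. The second case is excluded by $\mc S\cap\bar{\mc S}=\emptyset$. By the Stone-Weierstrass theorem, the closure of $\mc R_x$ on $\mc K$ contains all real continuous functions.

For the same reason no $z(A)$ is real. So there are finitely many functions $z_k$ with $\sum(\mathrm{Im}\,z_k)^2>0$ on $\mc K$. Since $i\,\mathrm{Im}\,z_k\in\mc R_x$, the closure contains the constant $i$, and hence $f$.

Let $f_1\in\mc R_x$ be close to $f$ on $\mc K$. It is bounded on all connections, say by $C$. Replace it by $f_1Q(|f_1|^2)$, where $Q$ is a real polynomial close to $\min\big(1,(\sup|f|+\frac12)/\sqrt t\big)$ on $[0,C^2]$. This gives the bound.
\end{proof}

\subsection{Approximation of kernels}
\begin{pps}\label{network}
There is a network such that, for every $\xi\in\mc S$, the equations
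\begin{equation}\label{neteq}
(D_A+H_A)\phi=0,\qquad F_A^+=\sigma(\phi)
\end{equation}
have no solution of class $L^5_1$.
\end{pps}
\begin{proof}
Only finitely many $\xi\in\mc S$ have a monopole for $g$. For these choose $K$ by Proposition \ref{linear}, and for the others take $K=0$. Given $C_1$, let $\mc K$ be the compact set of classes of connections, for $\xi\in\mc S$, with $\|F_A\|_5\le C_1$. We claim that for each $\tau>0$ there is a network whose $H_A$ is an integral operator with
\[
|H_A(x,y)|\le C_2\ \text{ for all } A,\qquad |H_A(x,y)-K_A(x,y)|\le\tau\ \text{ for } A\in\mc K,
\]
where $C_2$ is independent of $\tau$ and $C_1$.

Partition $M$ into finitely many Borel sets $M_\alpha$ of small diameter, with points $x_\alpha\in M_\alpha$. For $x\in M_\alpha$, let $\ell_x$ be the short geodesic from $x_\alpha$ to $x$. For $A\in\mc K$, $x\in M_\alpha$ and $y\in M_\beta$, the kernel $K_A(x,y)$ is uniformly close to
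\[
\Par_A(\ell_x)\,K_A(x_\alpha,x_\beta)\,\Par_A(\ell_y)^{-1}.
\]
Choose a path $\gamma$ from $x_\beta$ to $x_\alpha$ and an orthonormal basis $e_k$ of $T_{x_\alpha}M$. On $W_+$ we can write
\[
K_A(x_\alpha,x_\beta)=\sum_{k=1}^4f_k(A)\,e_k\Par_A(\gamma),
\]
where the $f_k$ are continuous, gauge invariant, and bounded by a fixed multiple of $\sup|K|$. Approximate them by Lemma \ref{SWei}. Since
$\pm z_{\lambda,s}(A)\,e_k\Par_A(\gamma)=\pm e_ks^{-1}\Par_A(\lambda)\Par_A(\gamma)$
is the transport of a bridge, the approximation is a finite sum $\sum t_\nu T_A(b_\nu)$ with $t_\nu\ge0$. It is bounded, for all $A$, independently of $\tau$ and $C_1$.

Prolong $b_\nu$ by $\ell_y$ and $\ell_x$, transporting $\Gamma$, to a bridge $b_\nu(x,y)$. Let $b'_\nu(x,y)$ be obtained by multiplying $\Gamma$ on the right by the volume element that acts as $\pm1$ on $W_\pm$. On positive spinors, $b$ and $b'$ have equal transports and opposite adjoint transports. Let $\mathfrak m$ be the sum, over $\alpha,\beta,\nu$, of the images of $\frac12t_\nu\,dx\,dy$ on $M_\alpha\times M_\beta$ under $b_\nu$ and $b_\nu'$. The second terms in \eqref{Hdef} cancel, and the claim follows.

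The bound $C_2$ gives $\|H_A\phi\|_{10}\le C_0\|\phi\|_{10}$. Take for $C_1$ the corresponding constant of Lemma \ref{compact}. If \eqref{neteq} had solutions for a sequence $\tau\to0$, their connections would eventually lie in $\mc K$. A subsequence would then converge to a solution of \eqref{lineareq}, a contradiction.
\end{proof}

\section{Manifolds with many handles}
In this section the network $\mathfrak m$ of Proposition \ref{network} is realized by a metric on a manifold with handles. The monopoles on that manifold will be subject to one holonomy condition for each handle.

\subsection{Construction}
A bridge $b$ determines an orientation-reversing isometry $R:T_qM\to T_pM$, independent of $A$, by the relation $T_A(b)\,v=-(Rv)\,T_A(b)$ between Clifford multiplications.

\begin{lemma}\label{place}
There are a constant $c_0>0$, numbers $\eps=\eps_j\to0$, metrics $g_j$, and for each $j$ finitely many bridges $b_i=(\gamma_i,\Gamma_i)$ from $q_i$ to $p_i$, such that, with $\delta=c_0\eps^{3/4}$:
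\begin{itemize}
\item[(i)] the measures giving mass $2\pi^2\eps^3$ to each $b_i$ converge weakly to $\mathfrak m$ on some $\mc B_{\ell'}$;
\item[(ii)] $g_j$ is bounded in $C^2$ and converges to $g$ in $C^1$, and the balls $B(x,\delta)$ about the endpoints $x$ are disjoint and flat for $g_j$;
\item[(iii)] the $\gamma_i$ are disjoint smooth arcs. Each meets the closed balls $\bar B(x,2\eps)$ only in an initial and a final radial segment, and the isometry $R_i$, defined using $g_j$, takes the first segment to the second.
\end{itemize}
\end{lemma}
\begin{proof}
For small $\tau$, partition $M$ into the Voronoi cells of a maximal $\tau$-separated set. Partition $\mc B_\ell$ into finitely many Borel sets $Q$ of diameter at most $\tau$, on each of which each endpoint stays in one cell. Take $\lfloor\mathfrak m(Q)/2\pi^2\eps^3\rfloor$ copies of one bridge of $Q$.

By the definition of a network, each cell contains at most $C\tau^4\eps^{-3}$ endpoints. If $c_0$ is small, independently of $\tau$, and $\eps$ is small, we can move these within their cells to mutual distance at least $5\delta$. Prolong the paths accordingly. Letting $\tau\to0$, and $\eps\to0$ fast enough, gives (i).

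For (ii), interpolate on $B(x,2\delta)$ between $g$ and the euclidean metric of normal coordinates at $x$. For (iii), make the paths piecewise geodesic and replace each passage through a ball $B(x,3\eps)$ by an arc on its boundary. This at most doubles the Lipschitz constants. Adjust the two ends inside the flat balls, which does not affect $R_i$. Smoothing and general position make the paths embedded and disjoint. These changes are uniformly small and keep the Lipschitz constants bounded, so (i) persists.
\end{proof}

Let $r$ be the distance to the nearest endpoint, and let $M^\circ=\{r\ge\eps\}$. Form a closed oriented manifold $Y=Y_j$ by gluing the boundary spheres of $M^\circ$ in pairs, by the conformal maps
\[
y\mapsto x=\eps^2R_iy/|y|^2 ,
\]
where $y$ and $x$ are flat coordinates centred at $q_i$ and $p_i$. The two shells $\eps\le r\le\delta$ form a \emph{neck} $N_i$.

Let $\beta(r)$ be a standard cut-off, equal to $1$ for $r\le\delta/4$ and to $0$ for $r\ge\delta/2$. Put
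\[
w=1+\beta\,\eps^2/r^2,\qquad \tilde g_j=w^2g_j .
\]
Near the glued spheres the inversion is an isometry of $\tilde g_j$, so $\tilde g_j$ is smooth on $Y$. We have $1\le w\le2$. Since $r^{-2}$ is harmonic,
\begin{equation}\label{scal}
s_{\tilde g_j}\ge-C(1+\eps^2\delta^{-4})\ge-C/\eps .
\end{equation}

The part of $\gamma_i$ in $M^\circ$ closes up to a smooth loop $c_i\subset Y$. Choose disjoint balls $B_i\subset M$ that are neighbourhoods of $\gamma_i\cup\bar B(p_i,2\eps)\cup\bar B(q_i,2\eps)$, and let $B_i^Y$ be the corresponding parts of $Y$.

Let $S$ be the spinor bundle of the spin structure of $B_i$, extended over the two flat balls and trivialized there by parallel frames. Put $T_i=\Gamma_i\circ\Par(\gamma_i):S_{q_i}\to S_{p_i}$. The gluing map lifts to spinors, with conformal weight $3/2$, by the two equivalent formulas
\begin{equation}\label{kelvin}
\psi(x)=\frac{\eps^3}{|x|^4}\,x\cdot T_i\psi(y),\qquad
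\psi(y)=\frac{\eps^3}{|y|^4}\,y\cdot T_i^*\psi(x).
\end{equation}
Indeed, $(x/|x|)\,T_i$ intertwines the Clifford multiplications under $R_i$ followed by the reflection in $x^\perp$, which is the normalized differential of the gluing map. This defines spin structures on $B_i^Y$ and on $N_i$.

Each $\xi$ determines a unique structure $\xi_Y$ on $Y$ that agrees with it on $M^\circ$, and $c(\xi_Y)^2=c(\xi)^2$. Write $W=S\otimes E$ on $B_i^Y$ and on $N_i$. We say that a connection is \emph{trivial on the loops} if $E$ has trivial holonomy along every $c_i$.

\begin{pps}\label{handles}
For large $j$ and every $\xi\in\mc S$, there is no monopole for $(Y_j,\tilde g_j,\xi_Y)$ whose connection is trivial on the loops.
\end{pps}

Suppose the contrary along a sequence. We regard each monopole as a solution $(A,\psi)$ of \eqref{conf} on $(M^\circ,g_j)$, and write $F=F_A$. All norms are taken for $g_j$; on a neck this means the flat metric of each half. The fields $F$ and $\psi$ are extended by zero over the removed balls. Constants, and the terms $o(1)$, are uniform in the necks and in the solutions.

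\subsection{Estimates on a neck}
Let $N$ be one neck and put $N(t)=N\cap\{r\le t\}$. We may view $N$ as an annulus in the conformal sphere $S^4$, covered by the two flat charts $x$ and $y$.

\begin{lemma}\label{neck}
There is a trivialization of $E$ over $N$ whose connection form $\alpha$ satisfies, for $4<s\le t<\infty$,
\begin{gather}
|\alpha|\le C_s\,r^{1-4/s}\|F\|_{L^s(N(4r))},\label{gauge}\\
\|F\|_{L^t(N(8\eps))}\le C_t\|F^+\|_{L^t(N(\delta/2))}+C_{s,t}\,\eps^{4/t}\delta^{-4/s}\|F\|_{L^s(N)} .\label{decay}
\end{gather}
\end{lemma}
\begin{proof}
The neck is conformal to a cylinder over the unit sphere $S^3$. Cover it by a chain of subcylinders of length between $1/2$ and $1$, with overlaps of definite size. On each, take the coclosed primitive of $F/2$ with Neumann boundary condition. Its $L^s_1$ norm, hence its supremum, is bounded by the $L^s$ norm of $F$ there.

On an overlap, two primitives differ by the differential of a function, which is bounded in $C^1$ in the same way if it has mean zero. Cutting off these functions patches the primitives to a global one, $\alpha$. As $N$ is simply connected, $\alpha$ is the connection form in some trivialization. Passing to the flat metrics gives \eqref{gauge}.

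For a self-dual $L^2$ form $\omega$ on $S^4$, there is a unique anti-self-dual $L^2$ form $\mc T\omega$ such that $\omega+\mc T\omega$ is closed. The operator $\mc T$ is conformally invariant. In a flat chart it is a Calder\'on-Zygmund convolution operator, bounded on $L^t$ and with kernel $O(|x|^{-4})$. We have
\[
d^-(\beta\alpha)=\mc T\big(\tfrac12\beta F^++(d\beta\wedge\alpha)^+\big).
\]
Split the argument into the parts supported in the two halves of $N$, and estimate each part in its own chart. On $N(8\eps)$ the two flat metrics are uniformly comparable. The term $\beta F^+$ gives the first term of \eqref{decay}. The other term is supported where $\delta/4\le r\le\delta/2$ and is bounded by $C\delta^{-4/s}\|F\|_{L^s(N)}$. Its transform has the same bound on $N(8\eps)$, a set of volume $O(\eps^4)$.
\end{proof}

\paragraph{Filling in the connection.} Let $\beta_1(r)$ vanish near $r\le\eps$ and equal $1$ for $r\ge2\eps$. On each neck replace $\alpha$ by $\hat\alpha=\beta_1\alpha$, and extend $E$ trivially over the removed balls. We obtain a smooth connection $\hat A$ for $\xi$ on $M$, with curvature $\hat F$. The difference $\hat F-F$ is supported where $r\le2\eps$, and \eqref{gauge} gives
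\begin{equation}\label{fill}
\|\hat F-F\|_s^s\le C\sum_i\|F\|_{L^s(N_i(8\eps))}^s .
\end{equation}
By \eqref{decay} with $t=s$, we get $\|\hat F-F\|_s\le C\|F^+\|_s+o(1)\|F\|_s$. Applying \eqref{CZ} to $\hat A$ and absorbing the last term, we find
\begin{equation}\label{global}
\|F\|_s\le C_s(1+\|F^+\|_s)\qquad\text{for each $s>4$ and large $j$.}
\end{equation}
By \eqref{maxp} and \eqref{scal}, $|F^+|\le C/\eps$. Taking $s=80$ in \eqref{global} and \eqref{gauge} yields
\begin{equation}\label{crude}
|\alpha|\le C\,r\,\eps^{-21/20},\qquad\text{hence}\qquad \delta\sup_N|\alpha|\le C\eps^{9/20}=o(1).
\end{equation}

Let $D_0$ be the flat Dirac operator and $G(x)=-x/(2\pi^2|x|^4)$ its fundamental solution.

\begin{lemma}\label{spinor}
Let $m=\sup_{N(\delta/2)}|\psi|$, and let $m'$ be the supremum of $|\psi|$ on $N\cap\{\delta/4\le r\le\delta/2\}$. Then
\[
m\le Cm'\qquad\text{and}\qquad\delta^4m^{10}\le C\int_N|\psi|^{10}.
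\]
\end{lemma}
\begin{proof}
The spinor $\beta\psi$ extends by zero to $S^4$, and $D_0(\beta\psi)=d\beta\cdot\psi-\beta\alpha\cdot\psi$. On each half, the right side is bounded by $Cm'/\delta+m\sup|\alpha|$. The Dirac operator of $S^4$ is invertible and conformally covariant. So $\beta\psi$ is a sum of two terms, each obtained in the chart of one half by convolving $G$ with the part of the right side supported in that half.

Each term is bounded in its own chart by $Cm'+Cm\,\delta\sup|\alpha|$. On the other half, the change of chart \eqref{kelvin} multiplies its norm by $(\eps/r)^3\le1$. By \eqref{crude}, $m\le Cm'+o(1)m$, which is the first assertion.

By \eqref{weitz} and \eqref{conf}, $|\psi|^2$ is subharmonic in the interior of each flat half. The mean value inequality then gives $\delta^4m'^{10}\le C\int_N|\psi|^{10}$.
\end{proof}

\subsection{The a priori bound and the limit}
\paragraph{Filling in the spinor.} Let $\beta_2(r)$ vanish for $r\le2\eps$ and equal $1$ for $r\ge3\eps$. For each endpoint $x$, using the trivialization of its neck, define on $B(x,\delta)$
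\[
\mu_x=d\beta_2\cdot\psi,\qquad \zeta_x=\beta\,(G*\mu_x),\qquad
f_x=\mu_x-D_{\hat A}\zeta_x=-d\beta\cdot(G*\mu_x)-\hat\alpha\cdot\zeta_x .
\]
Then $\phi=\beta_2\psi-\sum_x\zeta_x$ is a smooth positive spinor on $M$, and $D_{\hat A}\phi=\sum_xf_x$.

Outside the balls $B(x,\delta/2)$ we have $\phi=\psi$ and $w=1$. Inside one of them, let $m$ be the quantity of Lemma \ref{spinor} for the corresponding neck, and put $\omega=\min(1,\eps/r)$. Since $|\mu_x|\le Cm/\eps$, we have $|G*\mu_x|\le Cm\omega^3$. Using \eqref{crude} and $\delta^4=c_0^4\eps^3$, we obtain
\begin{equation}\label{pointwise}
|\phi-\psi|\le Cm\omega^3,\qquad
|f_x|\le Cm(1+\eps^{-1/20}\omega^2),\qquad
|F^+-\sigma(\phi)|\le Cm^2\omega^2 .
\end{equation}
The integrals of $\omega^{10}$, $\omega^{20}$ and $\omega^{30}$ are $O(\eps^4)=O(\eps\delta^4)$. Summing over the necks with Lemma \ref{spinor} gives
\[
\|\phi-\psi\|_{10}=o(1)\|\psi\|_{10},\qquad
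\|D_{\hat A}\phi\|_{10}\le C\|\psi\|_{10},\qquad
\|F^+-\sigma(\phi)\|_5=o(1)\|\psi\|_{10}^2 .
\]
It remains to estimate $\hat F-F$. By H\"older's inequality and \eqref{decay} with $s=5$ and $t=10$,
\[
\|F\|_{L^5(N(8\eps))}\le C\eps^{2/5}\|F\|_{L^{10}(N(8\eps))}
\le C(\eps/\delta)^{2/5}\big(\delta^{4/5}m^2+\|F\|_{L^5(N)}\big).
\]
With \eqref{fill}, \eqref{global} and Lemma \ref{spinor}, this gives $\|\hat F-F\|_5=o(1)(1+\|\psi\|_{10}^2)$.

Thus the pairs $(\hat A,\phi)$ satisfy the hypotheses of Lemma \ref{compact}. After gauge transformations, a subsequence converges uniformly to a pair $(A_\infty,\phi_\infty)$, for some $\xi\in\mc S$, with $F_{A_\infty}^+=\sigma(\phi_\infty)$. On the shells defining $m'$, \eqref{pointwise} gives $m'\le\sup|\phi|+o(1)m$. So the numbers $m$ are now uniformly bounded.

\paragraph{The limit equation.} Fix a smooth negative spinor $\chi$, in the gauge in which the sequence converges. On $B(x,\delta)$, the transformation from this gauge to the neck trivialization has derivative bounded by $C+|\hat\alpha|$. By \eqref{crude}, both $\chi$ and $\phi$ therefore have oscillation $o(1)$ on this ball in the neck trivialization. By \eqref{pointwise} we have $\int|f_x|\le C\eps^3$, and there are $O(\eps^{-3})$ endpoints. Hence
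\begin{equation}\label{sum}
\int_M\langle D_{\hat A}\phi,\chi\rangle=\sum_x\Big\langle\int f_x,\ \chi(x)\Big\rangle+o(1).
\end{equation}

Let $n$ be the unit radial vector at $p=p_i$. We have $\int D_0\zeta_p=0$, and
$\int|\hat\alpha\cdot\zeta_p|\le C\eps^{-21/20}\eps^3\delta^2=o(\eps^3)$.
Apply Stokes' theorem to $(1-\beta_2)\psi$, using $D_0\psi=-\alpha\cdot\psi$, and then apply \eqref{kelvin}:
\[
\int f_p=\int\mu_p+o(\eps^3)=\int_{\partial B(p,\eps)}n\cdot\psi+o(\eps^3)
=-2\pi^2\eps^3\,T_i\,\bar\psi(\eps)+o(\eps^3).
\]
Here $\bar\psi(t)$ is the mean of $\psi$ over $\partial B(q_i,t)$.

The derivative of $\bar\psi(t)$ is the mean of $-n\cdot D_0\psi$, since the angular part of $n\cdot D_0$ has mean zero. So \eqref{crude} gives $\bar\psi(\eps)=\bar\psi(\delta/2)+o(1)$. As $\psi=\phi$ on $r=\delta/2$, this equals $\phi(q_i)+o(1)$.

We now use that $A$ is trivial on the loops. In the neck trivialization, the transport of $E$ along the part of $\gamma_i$ in $M^\circ$ equals $1$. The transport for $\hat A$ along the whole of $\gamma_i$ differs from it only on the two radial segments, by $O(\eps\sup|\alpha|)$. Hence $T_i=T_{\hat A}(b_i)+o(1)$. The same computation applies at $q_i$, with the second formula in \eqref{kelvin}. Therefore
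\[
\int f_{p_i}=-2\pi^2\eps^3\big(T_{\hat A}(b_i)\phi(q_i)+o(1)\big),\qquad
\int f_{q_i}=-2\pi^2\eps^3\big(T_{\hat A}(b_i)^*\phi(p_i)+o(1)\big).
\]
Insert this in \eqref{sum}. By Lemma \ref{place}(i) and the continuity of the transport, the limit is
\[
\int\langle D_{A_\infty}\phi_\infty,\chi\rangle=-\int\langle H_{A_\infty}\phi_\infty,\chi\rangle .
\]
So $(A_\infty,\phi_\infty)$ solves \eqref{neteq}. This contradicts Proposition \ref{network} and proves Proposition \ref{handles}.\hfill$\Box$

\section{Cancellation of the handles}\label{secsurgery}
We fix $(Y,\tilde g)=(Y_j,\tilde g_j)$ as in Proposition \ref{handles}, so the number of handles is now fixed. We return to $M$ by surgery on the loops $c_i$, and show that the surgery imposes the holonomy conditions.

\subsection{Metrics on the surgered manifold}
The two classes of normal framings of $c_i$ correspond to the two spin structures near $c_i$. Choose the framing for which the spin structure of $B_i^Y$ extends over the piece $D^2\times S^2$ glued in by the surgery.

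The loop $c_i$ crosses its handle once, transversally. By handle cancellation, the surgery turns $B_i^Y$ back into a ball. The result is thus identified with $M$ by a diffeomorphism equal to the identity outside the $B_i$. Away from the loops, $\xi$ agrees with $\xi_Y$. The bundle $E$ extends over $D^2\times S^2$, and it has degree zero on $S^2$ because this sphere lies in a ball.

\paragraph{Flattening.} In tubular coordinates $(t,y)\in S^1\times B^3$ adapted to the framing, with $t$ the arc length, we have $\tilde g=dt^2+|dy|^2+O(|y|)$. Cutting off the error term on shrinking tubes gives metrics that converge tamely to $\tilde g$. The holonomy of $E$ is continuous under uniform convergence of connections. By Lemma \ref{compact}, the conclusion of Proposition \ref{handles} holds for one of these metrics. So we may assume that $\tilde g=dt^2+|dy|^2$ for $r:=|y|\le r_0$, near each $c_i$.

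\paragraph{The surgery.} Choose a smooth concave function $\Phi$ with $\Phi(u)=1+u$ for $0\le u\le3$ and $\Phi(u)=\frac52\sqrt u$ for $u\ge5$. It is obtained by rounding the corner of these two graphs at $u=4$. For small $\tau$, let $\Theta(r)=\Phi(\tau/r)$ for $r\le r_0/2$, and interpolate to $\Theta=1$ near $r_0$ by a fixed cut-off. On the tube use the metric
\[
dt^2+\Theta^4|dy|^2 .
\]
The function $\Phi(\tau/r)$ is superharmonic on $\R^3\setminus\{0\}$, so the scalar curvature of this metric is at least $-C\tau$. For $r\le\tau/5$ the metric is the product of the circle, an interval, and a sphere of radius $25\tau/4$.

Cut at $r=\tau/10$ and attach the product of this sphere with a disc. Give the disc a metric of area at most $1/n$, which is a product near its boundary circle, of the length of $c_i$. Then choose $\tau=\tau_n\le1/n$ so small that the attached piece has positive scalar curvature.

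We obtain metrics $g'_n$ on $M$ with bounded volume and with scalar curvature bounded below. They converge smoothly to $\tilde g$ on compact subsets of $Y\setminus\bigcup c_i$. The region bounded by the tube of radius $r$ is a warped product
\begin{equation}\label{warped}
\big(\Sigma_r\times S^2,\ g_\Sigma+\varrho^2g_{S^2}\big),\qquad \mathrm{Area}(\Sigma_r)\le 1/n+Cr ,
\end{equation}
where $\Sigma_r$ is a disc and $\varrho$ is a function on it. The area bound holds because $\Theta$ is uniformly bounded for $r\ge\tau/10$.

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
We show that $g'_n$ has no monopole, for any $\xi\in\mc S$, when $n$ is large. Suppose that $(A_n,\psi_n)$ are monopoles along a sequence. By \eqref{maxp}, $\psi_n$ and $F_{A_n}^+$ are uniformly bounded. Since $c(\xi)^2$ is bounded below, $\|F_{A_n}\|_2$ is bounded. Pairing with closed forms supported outside the $B_i$ bounds the fundamental classes, so we may fix $\xi$. By Coulomb gauge fixing and interior elliptic estimates, a subsequence converges smoothly on compact sets, up to gauge, to a monopole $(A,\psi)$ on $Y\setminus\bigcup c_i$. It has $\psi$ bounded and $F_A\in L^2$.

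The limit extends over the loops. Indeed, a cut-off at distance $r$ from them has gradient of $L^2$ norm $O(r^{1/2})$. So $F_A$ is closed on $Y$ as a distribution. As $F_A^+$ is bounded, $F_A\in L^p$ for all finite $p$. Removing the loops does not change $H^1(Y)$ and is injective on $H^2(Y)$. Hence $A$ is gauge equivalent to an $L^p_1$ connection for $\xi_Y$. The same cut-offs show that $D_A\psi=0$ weakly on $Y$. By elliptic regularity, $(A,\psi)$ is gauge equivalent to a smooth monopole on $Y$.

It remains to compute the holonomy along $c_i$. Let $\Omega$ be the area form of the unit sphere, pulled back to \eqref{warped}. Then $*\Omega=\varrho^{-2}\mathrm{vol}_\Sigma$. Since $F_{A_n}$ has zero integral over each sphere, $\int F_{A_n}\wedge*\Omega=0$. Therefore
\[
\Big|\int_{\Sigma_r\times S^2}F_{A_n}\wedge\Omega\Big|
=\Big|\int_{\Sigma_r\times S^2}F_{A_n}^+\wedge(\Omega+*\Omega)\Big|
\le C\,\mathrm{Area}(\Sigma_r)\le C(1/n+r).
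\]
So the flux of $F_{A_n}$ through the disc $\Sigma_r\times\{u\}$ has mean $O(1/n+r)$ as $u$ ranges over $S^2$. The difference of the fluxes at two points of $S^2$ is the flux through an annulus in the tube of radius $r$. As $n\to\infty$, it converges uniformly to the corresponding flux of $F_A$, which is $O(r)$.

The flux through the disc determines the holonomy of $E$ along its boundary. For $A$, the holonomy along $S^1\times\{ru\}$ is therefore $1+O(r)$. Letting $r\to0$, we see that $A$ is trivial on the loops. This contradicts Proposition \ref{handles}.
\end{proof}

\begin{proof}[Proof of the theorem of the introduction]
If the invariant is non-zero, every metric has a monopole \cite{Witten,BF}. For the converse, let $\mc S$ be the set of structures in the last assertion of the theorem. Since $b_+>0$, a generic metric $g$ is $c$-good for every non-torsion class $c$ \cite[\S4.3]{DK}. By Proposition \ref{topology}, every $\xi\in\mc S$ is removable at $g$. Theorem \ref{main} gives a metric without monopoles for any $\xi\in\mc S$, and this condition is $C^1$-open by Lemma \ref{compact}.
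\end{proof}

\subsection{Consequences}\label{conseq}
When $b_+\ge b_1+2$, the theorem identifies the non-torsion monopole classes with the non-torsion classes of non-zero Bauer-Furuta invariant. In particular, the invariant $\beta^2(M)$ of \cite{LeBrun}, defined from the convex hull of the monopole classes, is determined by the Bauer-Furuta invariants.

Ishida and LeBrun \cite{IL} use monopole classes on connected sums of at most four almost complex manifolds. The next statement shows that these classes are not monopole classes for larger sums.

\begin{cor}
Let $M$ be a connected sum of at least five closed almost complex 4-manifolds, each with $b_1=0$ and $b_+>0$. Let $\xi$ be the sum of their canonical $Spin^c$-structures, and suppose that $c(\xi)$ is not torsion. Then $M$ has a metric for which ($SW_\xi$) has no solution.
\end{cor}
\begin{proof}
By \cite[Theorem 1.1 and \S1]{Bauer}, the invariant of a connected sum is the smash product of the invariants of the summands, and it vanishes for a sum of five such manifolds. Apply part (a) of the theorem.
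\end{proof}

\begin{remark}
Part (b) applies to the non-torsion structures pulled back to $S^1\times N$ from a closed oriented 3-manifold $N$ with $b_1(N)\ge2$. Kronheimer \cite{Kronheimer} proved genus bounds on such products even when the invariants vanish. His classes are sometimes described as monopole classes that the invariants do not detect; see \cite[\S3]{LeBrun}. By (b), this description cannot hold in the literal sense of a solution on the closed manifold for every metric. Our theorem does not affect the genus bounds. It also says nothing against the existence of monopoles for product metrics, or on covering spaces.
\end{remark}

\end{document}
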